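\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Betti numbers and giant components]{On the Betti numbers and the giant components of Gaussian random zero sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
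We prove a law of large numbers for every Betti number of the zero set of a Gaussian ensemble on a closed manifold, in any codimension. Earlier work gave upper and lower bounds, the lower bound being the contribution of the small components. For ensembles with isotropic local limits, we show that this lower bound is the limit in the bottom and top degrees, and in no other degree. The main step concerns isotropic Gaussian fields with i.i.d.\ components and polynomially decaying covariance: their zero sets have an unbounded component whenever they have dimension at least two. For monochromatic random waves this proves a conjecture of Sarnak.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $F:\R^n\to\R^m$, $0<m<n$, be a smooth non-degenerate stationary Gaussian field. Its zero set $Z(F)$ is a.s.\ a submanifold of dimension $d\equiv n-m$. Such fields describe, at the scale $1/L$, ensembles $\{F_L\}$ on a closed manifold $X$, such as random polynomials and random Laplace eigenfunctions. For $m=1$, Nazarov and Sodin~\cite{NS16} proved a law of large numbers for the number of components of $Z(F_L)$. Sarnak and Wigman~\cite{SW19} refined it by topological type, and Lin~\cite{Lin} extended both results to all $m$.

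The Betti numbers $b_l$ with $1\le l\le d-1$ are harder, because one giant component may carry a positive share of them. Gayet and Welschinger~\cite{GW15,GW16} found their order of growth for random real algebraic submanifolds. Wigman~\cite{W21} ($m=1$) and Lin (all $m$) found the density $\bar\nu_l$ contributed by the small components, and Theorem~1.10 of~\cite{Lin} states that
\begin{equation}\label{E:Lin}
\int_X\bar\nu_l(x)\,dx\le\liminf_{L\to\infty}\frac{\E\, b_l(Z(F_L))}{L^n}\le\limsup_{L\to\infty}\frac{\E\, b_l(Z(F_L))}{L^n}\le C|X|.
\end{equation}
Both papers leave open whether the limit exists. Wigman also asks whether the lower bound is the true value, and points to numerical evidence against it. Convergence in balls of radius $O(1/L)$ was studied in~\cite{LS24}. The recent limit theorems of~\cite{McA26} cover bounded weights on components and the Euler characteristic, but not these Betti numbers.

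Whether giant components exist at all is a percolation problem. Sarnak conjectured that, for $n\ge3$, the monochromatic random wave has an unbounded level surface at every level near $0$; see~\cite[Section~1.2]{DRRV}. Duminil-Copin, Rivera, Rodriguez and Vanneuville~\cite{DRRV} proved the corresponding statement for a class of scalar fields with positive, rapidly decaying correlations. Rivera~\cite{Riv21} deduced the conjecture for sufficiently large $n$. To our knowledge, the low dimensions, including $n=3$, have remained open, and so has the case $m\ge2$.

We prove that the limit in \eqref{E:Lin} exists, decide for isotropic fields when it equals the lower bound, and prove Sarnak's conjecture together with its analogue in every codimension.

\subsection{Main Results}

\subsubsection{Stationary Gaussian Fields on Euclidean Spaces}

We write $\E$ and $\PP$ for expectation and probability. In this paper, $F=(f_1,\dots,f_m)$ is called \textit{isotropic} if the $f_i$ are i.i.d.\ centered stationary Gaussian functions whose spectral measure $\mathfrak m$ is nonzero, invariant under rotations, and satisfies
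\begin{equation}\label{E:Spectral}
\int_{\R^n}\big(|\xi|^{-a_0}+|\xi|^6\big)\,d\mathfrak m(\xi)<\infty\qquad\text{for some }a_0\in(0,1).
\end{equation}
The sixth moment is the smoothness assumption of~\cite{Lin}. The negative moment says that the covariance decays at some polynomial rate, however slow. The covariance may change sign.

\begin{example}
The Bargmann--Fock model has spectral density $ce^{-|\xi|^2/2}$, and Black-Body radiation has spectral density $c|\xi|/(e^{|\xi|}-1)$. For Berry's monochromatic random waves, $\mathfrak m$ is the uniform measure on $\Sph^{n-1}$. All three are isotropic.
\end{example}

Let $C_R\equiv(-R,R)^n$, and let $b_l$ denote Betti numbers over $\R$. As in~\cite{Lin}, $\beta_l(R;F)$ is the sum of $b_l$ over the components of $Z(F)$ contained in $C_R$. By Theorem~1.4 there, under the assumptions of the next theorem,
\[
\nu_{l;F}\equiv\lim_{R\to\infty}\E\beta_l(R;F)/|C_R|
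\]
exists. We first define the constant that also sees the unbounded components.

\begin{theorem}\label{T:Local}
Let $F:\R^n\to\R^m$ be a centered stationary Gaussian field with $C^6$ covariance and with $(F(0),\nabla F(0))$ non-degenerate. Let $0\le l\le n-m$, and let $R\to\infty$ through integers.
\begin{itemize}
\item[(1)] $b_l(Z(F)\cap\overline{C_R})/|C_R|$ converges a.s.\ and in $L^1$. We denote the mean of the limit by $\mu_{l;F}$.
\item[(2)] If translations act ergodically, the limit equals $\mu_{l;F}$ a.s.
\item[(3)] $\mu_{l;F}\ge\nu_{l;F}$, with equality for $l=0$ and $l=n-m$.
\end{itemize}
\end{theorem}

The next two theorems are the core of the paper.

\begin{theorem}\label{T:Perc}
Let $F:\R^n\to\R^m$ be isotropic and $n-m\ge2$. There is a $\delta>0$ such that a.s., for every $z\in\R^m$ with $|z|\le\delta$, the set $F^{-1}(z)\cap(\R^{m+2}\times\{0\})$ has an unbounded connected component.
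\end{theorem}

For $m=1$ and monochromatic waves, this is Sarnak's conjecture as stated in~\cite{DRRV}, for every $n\ge3$. The condition $n-m\ge2$ cannot simply be dropped, since the nodal lines of the planar Bargmann--Fock field are bounded~\cite{Al96}.

\begin{theorem}\label{T:Gap}
Let $F:\R^n\to\R^m$ be isotropic. Then $\mu_{l;F}>\nu_{l;F}$ for every $l$ with $1\le l\le n-m-1$.
\end{theorem}

\subsubsection{Gaussian Ensembles on Manifolds}

Let $X$ be a closed smooth Riemannian $n$-manifold. We consider \textit{weakly tame} ensembles $F_L:X\to\R^m$ (Definition~\ref{D:Tame}). These are the tame ensembles of~\cite{Lin} with the two-point assumption $(B4)$ removed. At almost every $x$ they have a stationary local limit $F_x$ on $T_xX$, and we put $\bar\mu_l(x)\equiv\mu_{l;F_x}$ and $\bar\nu_l(x)\equiv\nu_{l;F_x}$.

\begin{theorem}\label{T:Global}
Let $\{F_L\}$ be weakly tame on $X$, and let $0\le l\le n-m$.
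\begin{itemize}
\item[(1)] The function $\bar\mu_l$ is bounded and measurable, and
\[
\lim_{L\to\infty}\E\bigg|\frac{b_l(Z(F_L))}{L^n}-\int_X\bar\mu_l(x)\,dx\bigg|=0.
\]
\item[(2)] If $F_x$ is isotropic for $x$ in a set of positive volume, then $\int_X\bar\mu_l=\int_X\bar\nu_l$ if and only if $l\in\{0,n-m\}$.
\end{itemize}
\end{theorem}

\begin{example}
Let $Z_k\subset\Sph^n$ be the common zero set of $m$ independent Kostlan polynomials of degree $k$. Here $L=\sqrt k$ and the local limit $F$ is the Bargmann--Fock field. Hence $k^{-n/2}b_l(Z_k)\to\mu_{l;F}|\Sph^n|$ in $L^1$, and the limit exceeds $\nu_{l;F}|\Sph^n|$ in every intermediate degree. The theorem applies in the same way to random spherical harmonics, and to complex arithmetic random waves along radii whose lattice points equidistribute.
\end{example}

\begin{remark}
The proofs work for coefficients in any field, and for sections of vector bundles, so $\Sph^n$ may be replaced by $\R P^n$ in the Kostlan example. We do not prove Theorems~\ref{T:Perc} and~\ref{T:Gap} without isotropy. We also do not decide whether the unbounded component is unique, or whether zero curves percolate when $n-m=1$ and $n\ge3$. In that last case there are no intermediate Betti numbers.
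\end{remark}

We now describe the methods. The existence of the limits is the easier part. We cut the zero set along a grid and keep all the pieces, which makes Betti numbers additive up to boundary terms. This idea was used for random complexes in~\cite{YSA17}.

For Theorem~\ref{T:Perc}, we delete the small clusters where $F$ is nearly singular, and keep only the part of $Z(F)$ close to a hyperplane. A Borsuk--Ulam argument shows that, if $d\ge2$, what remains cannot be strongly subcritical. Deleting less acts as a sprinkling, and a sharp threshold argument then gives percolation. The plan resembles the strict monotonicity argument of~\cite{AG91}. Sharpness for scalar Gaussian fields was proved by Severo~\cite{Sev21} and, using finite-range decompositions, by Muirhead~\cite{Mui22}, who notes that monochromatic waves have no such decomposition. They do have an approximate one near a hyperplane, which is why we work there. Our threshold argument follows the exploration method of~\cite{DRT19}, with a ghost field as in~\cite{Hut20}, Lipschitz thresholds as in~\cite{MRV23}, and an iteration like Menshikov's~\cite{Men86}. Its main tool is a variant of the Schramm--Steif inequality~\cite{SS10} in which rare large values are given away for free.

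For Theorem~\ref{T:Gap}, we attach a handle to an unbounded component by a Cameron--Martin shift, as shifts replace local modifications in~\cite{Sev21}. For monochromatic waves the shift must solve the Helmholtz equation, and we build it from Gaussian beams.

Section~\ref{S:Cubes} contains the estimates on cubes, and Section~\ref{S:LLN} proves the laws of large numbers. Sections~\ref{S:Perc} and~\ref{S:Gap} prove Theorems~\ref{T:Perc} and~\ref{T:Gap}. Three computations are placed in the appendices.

The constants $c,C>0$ may change from line to line. We set $\|G\|_{C^2(U)}\equiv\sup_U\max\{|G|,|\nabla G|,|\nabla^2G|\}$, with operator norms, and $\lambda(G(x))$ is the $m$-th singular value of $\nabla G(x)$. For the Cameron--Martin theorem, Borell's inequality, hypercontractivity and Malliavin derivatives, we refer to~\cite{Bog98}.

\section{Zero Sets on Cubes}\label{S:Cubes}

\begin{definition}
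A Gaussian field $F$ satisfies the \textit{$(M,k_1)$-assumptions} on an open set $U\subset\R^n$ if:
\begin{itemize}
\item[$(A1)$] $F$ is centered, and the covariance matrix of $(F(x),\nabla F(x))$ is at least $k_1\mathrm{Id}$ for all $x\in U$, where $k_1>0$;
\item[$(A2)$] the derivatives $\partial_x^\alpha\partial_y^{\alpha'}K(x,y)$ of its covariance kernel, $|\alpha|,|\alpha'|\le3$, are continuous and bounded by $M$.
\end{itemize}
\end{definition}

By Kolmogorov's theorem (see \cite[Appendix~A]{NS16}), the $C^{2+1/2}$-norm of $F$ on a unit ball well inside $U$ has moments of all orders, bounded in terms of $M$. If $\lambda(F(x))\le\eps$, then some row of $\nabla F(x)$ is within $\sqrt m\,\eps$ of the span of the others, which has codimension at least $n-m+1$. Hence
\begin{equation}\label{E:Small}
\PP\big(\max\{|F(x)|,\lambda(F(x))\}\le\eps\big)\le C\eps^m\eps^{n-m+1}=C\eps^{n+1}.
\end{equation}
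For the restriction of $F$ to an affine subspace of dimension $j\ge m$, the same holds with $j$ in place of $n$.

By a \textit{cell} we mean a compact simple convex polytope in $\R^n$, of any dimension, with at most $4n$ facets. For a fixed cell $S$, Bulinskaya's lemma shows that $0$ is a.s.\ a regular value of $F$ on every face of $S$. Then $Z(F)\cap S$ is a manifold with corners, and by Thom's isotopy theorem its homeomorphism type is stable under $C^2$-small perturbations. Write $b\equiv\sum_lb_l$ and $q\equiv1+1/(2n)$.

The first lemma uses total curvature as in~\cite{Lin} and negative moments as in~\cite{NS16}. It needs no two-point assumption.

\begin{lemma}\label{L:Moment}
Let $S$ be a cell covered by $N$ unit cubes, and let $F$ satisfy the $(M,k_1)$-assumptions on the $2$-neighborhood of $S$. Then
\[
\|b(Z(F)\cap S)\|_{L^q}\le C(n,M,k_1)N.
\]
\end{lemma}

\begin{proof}
For a compact smooth manifold with corners and almost every $v\in\Sph^{n-1}$, the total Betti number is at most the number of critical points of $x\cdot v$ on the strata~\cite{GM88}. Average over $v$ and apply the area formula to the Gauss maps of the strata, as in~\cite{CL58}. This gives
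\begin{equation}\label{E:CL}
b(Z(F)\cap S)\le C\sum_{S'}\int_{Z(F)\cap S'}|\mathrm{II}|^{j-m}\,d\mc H^{j-m},
\end{equation}
where $S'$ runs over the faces of $S$ of dimension $j\ge m$, and $\mathrm{II}$ is the second fundamental form of $Z(F)\cap S'$. By approximation, \eqref{E:CL} holds for $C^2$ maps.

Fix $S'$ and work in its affine span. Put $\delta\equiv\max\{|F|,\lambda(F)\}$ there. Let $T$ be the part of $S'$ in one unit cube, let $T^+$ be its $1$-neighborhood, and let $W\equiv1+\|F\|_{C^2(T^+)}$. For $y\in Z(F)\cap T$, set $r(y)\equiv c\delta(y)/W$ with $c$ small. Then $|\mathrm{II}(y)|\le C/r(y)$, and $\delta(y)/2\le\delta\le2\delta(y)$ on $B(y,r(y))$. Moreover, $Z(F)\cap B(y,10r(y))$ lies in a Lipschitz graph, so it has measure at most $Cr(y)^{j-m}$. Thus, for a given $x$, the points $y$ with $x\in B(y,r(y))$ have measure at most $C(\delta(x)/W)^{j-m}$. By Fubini's theorem,
\[
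\int_{Z(F)\cap T}r(y)^{m-j}\,dy\le C\int_{Z(F)\cap T}\int_{B(y,r(y))}r(y)^{m-2j}\,dx\,dy\le C\int_{T^+}\Big(\frac W{\delta(x)}\Big)^jdx.
\]
Since $jq<j+1$, the right side is bounded in $L^q$ by \eqref{E:Small} and H\"older's inequality. Now sum over $T$ and $S'$.
\end{proof}

For a cell $S$, let $e(S)\equiv\sum_{S'}b(Z(F)\cap S')$, the sum being over the proper faces of $S$.

\begin{lemma}\label{L:Add}
Let $Y$ be an $n$-dimensional cell or a closed $n$-manifold, divided face to face into finitely many $n$-dimensional cells $S$, or diffeomorphic images of such cells. If $0$ is a regular value of $F$ on every face, then
\[
\Big|b_l(Z(F)\cap Y)-\sum_Sb_l(Z(F)\cap S)\Big|\le C(n)\sum_Se(S).
\]
\end{lemma}

\begin{proof}
Let $b_l^c$ and $b^c$ denote the dimensions of cohomology with compact supports. If $Y_1$ is closed in $Y_2$, the long exact sequence gives
\[
|b_l^c(Y_2)-b_l^c(Y_2\setminus Y_1)|\le b^c(Y_1).
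\]
It also shows that each of $b^c(Y_1)$, $b^c(Y_2)$, $b^c(Y_2\setminus Y_1)$ is at most the sum of the other two. By induction on the dimension, the part of $Z(F)$ in a union of faces has $b^c\le C\sum b(Z(F)\cap S')$, summed over the faces in that union. Now remove the $(n-1)$-skeleton from $Z(F)\cap Y$, and also from the disjoint union of the sets $Z(F)\cap S$. The same space remains in both cases.
\end{proof}

\section{Proof of Theorem~\ref{T:Local} and Theorem~\ref{T:Global}}\label{S:LLN}

\begin{proof}[Proof of Theorem~\ref{T:Local}]
Write $B(S)\equiv b_l(Z(F)\cap S)$. Fix an integer $r$ and cut $\overline{C_R}$ along the grid $r\Z^n$. Lemma~\ref{L:Add} gives
\[
\Big|B(\overline{C_R})-\sum_{S\subset\overline{C_R}}B(S)\Big|\le C\sum_{S\subset\overline{C_R}}e(S)+C\sum_{S\cap\partial C_R\ne\emptyset}e'(S).
\]
Here $S$ runs over grid cubes, and $e'(S)$ is the sum of $b(Z(F)\cap S')$ over all coordinate boxes $S'\subset S$ with integer vertices. All summands are integrable by Lemma~\ref{L:Moment}. By the pointwise ergodic theorem for $r\Z^n$, the three sums divided by $|C_R|$ converge a.s. The last limit is $0$, and the second has mean at most $C/r$. So the difference between the upper and lower limits of $B(\overline{C_R})/|C_R|$ has mean at most $C/r$ for every $r$, and therefore vanishes. The $L^q$ bound gives convergence in $L^1$. This proves (1).

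For $v\in\R^n$, cut each of $\overline{C_R}$ and $v+\overline{C_R}$ along the hyperplanes bounding the other. The two lemmas give $\E|B(v+\overline{C_R})-B(\overline{C_R})|=O(R^{n-1})$. So the limit is invariant under translations, which proves (2).

The difference $B(\overline{C_R})-\beta_l(R;F)$ is the $l$-th Betti number of the components of $Z(F)\cap\overline{C_R}$ that meet $\partial C_R$. It is nonnegative. It vanishes for $l=n-m$, since these components have boundary. For $l=0$ it is at most $e(\overline{C_R})$, which has mean $O(R^{n-1})$. This proves (3).
\end{proof}

The constant does not depend on the shape of the cube. Indeed, let $P$ be a parallelepiped, and cut $RP$ along a generic translate of $r\Z^n$. The pieces are cells, so
\[
\E B(RP)/|RP|=r^{-n}\E B([0,r]^n)+O(1/r)+O(r/R).
\]
Letting $R\to\infty$ and then $r\to\infty$ through even integers, we get
\begin{equation}\label{E:Linear}
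\mu_{l;F\circ T}=|\det T|\,\mu_{l;F}\qquad\text{for }T\in GL_n(\R).
\end{equation}

\begin{definition}\label{D:Tame}
A Gaussian ensemble $\{F_L\}$ on $X$ is \textit{weakly tame} if the following hold in every chart $U\subset\R^n$.
\begin{itemize}
\item[(1)] For each open $U'\Subset U$ there are $M,k_1$ such that $F_L(\cdot/L)$ satisfies the $(M,k_1)$-assumptions on $LU'$ for all large $L$.
\item[(2)] For almost every $x\in U$, the finite-dimensional distributions of $F_L(x+\cdot/L)$ converge to those of an ergodic stationary Gaussian field $F_x$.
\end{itemize}
\end{definition}

These are the conditions $(B1)$--$(B3)$ of~\cite{Lin}. The fields $F_x$ inherit the $(M,k_1)$-assumptions.

\begin{proof}[Proof of Theorem~\ref{T:Global}]
Take a smooth triangulation of $X$. Divide each simplex into the $n+1$ pieces on which one barycentric coordinate is the largest. The ratios of the other coordinates to that one identify each piece with the cube $[0,1]^n$ in a chart. By Lemmas~\ref{L:Moment} and~\ref{L:Add}, $b_l(Z(F_L))$ is the sum of the Betti numbers over these cubes, up to an error $O(L^{n-1})$ in $L^1$. By \eqref{E:Linear}, it is enough to show in one chart that
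\begin{equation}\label{E:Chart}
L^{-n}b_l(Z(F_L)\cap[0,1]^n)\to\int_{[0,1]^n}\mu_{l;F_x}\,dx\qquad\text{in }L^1.
\end{equation}

Fix an integer $R$ and divide $[0,1]^n$ into $N^n$ equal cubes, $N=\lfloor L/(2R)\rfloor$. Let $S_L(x)$ be the one containing $x$, and put $Y_L(x)\equiv(N/L)^nb_l(Z(F_L)\cap S_L(x))$. The two lemmas give, for large $L$,
\[
\|Y_L(x)\|_{L^q}\le C,\qquad\E\bigg|L^{-n}b_l(Z(F_L)\cap[0,1]^n)-\int_{[0,1]^n}Y_L(x)\,dx\bigg|\le\frac CR.
\]
For almost every $x$, tightness shows that $F_L(x+\cdot/L)\to F_x$ in law in $C^2_{\rm loc}$. The cubes $L(S_L(x)-x)$ have bounded centers and side lengths tending to $2R$. By the stability of the zero set and the stationarity of $F_x$, along every subsequence on which the centers converge, $Y_L(x)$ converges in law to $b_l(Z(F_x)\cap\overline{C_R})/|C_R|$. So it converges along the full sequence, and by uniform integrability
\[
\lim_{R\to\infty}\lim_{L\to\infty}\E|Y_L(x)-\mu_{l;F_x}|=0.
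\]
In particular $\mu_{l;F_x}=\lim_R\lim_L\E Y_L(x)$ is bounded and measurable. Dominated convergence gives \eqref{E:Chart}, and so (1). Part (2) follows from Theorem~\ref{T:Local}(3) and Theorem~\ref{T:Gap}.
\end{proof}

\section{Proof of Theorem~\ref{T:Perc}}\label{S:Perc}

From now on $F$ is isotropic, $n\ge m+2$, and constants may depend on the law of $F$. We write $x=(x',x_n)$ and $\HH\equiv\{x_n\ge0\}$.

\subsection{The Robust Part of the Zero Set}

For $G\in C^2(\R^n,\R^m)$ and a constant $A$, define
\[
\omega_G(x)\equiv\min\Big\{\min_{\overline{B(x,1)}}\max\{|G|,\lambda(G)\},\ A-\|G\|_{C^2(\overline{B(x,1)})}\Big\}.
\]
This continuous function is small where $G$ is nearly singular or too large. The following lemma is proved in Appendix~\ref{A:Bad}.

\begin{lemma}\label{L:Bad}
There are $A>1$ and $\tau\in(0,1/2)$ with the following property. Let $\mc B\equiv\{\omega_F\le2\tau\}$. For $r\ge1$, the probability that a component of $\mc B$ meets a given unit cube and has diameter at least $r$ is at most $Ce^{-r^c}$.
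\end{lemma}

Fix these $A$ and $\tau$. We need a layer along $\partial\HH$ that grows thicker where $\omega_G$ is small. For $x\in\HH$, let $H_G(x)$ be the number
\[
\inf_\gamma\max_{y\in\gamma}\min\{\omega_G(y),\tau y_n\},
\]
truncated to $[0,\tau]$, where $\gamma$ runs over paths in $\HH$ from $x$ to $\partial\HH$. Adding a short segment or a vertical segment to a path gives the following properties.
\begin{itemize}
\item[$(H1)$] $H_G$ is continuous, vanishes on $\partial\HH$, and is locally constant on $\{\omega_G<H_G\}$.
\item[$(H2)$] For $0<s\le\tau$, we have $H_G(x)<s$ if and only if either $x_n<s/\tau$, or a path in $\HH\cap\{\omega_G<s\}$ joins $x$ to $\{y_n<s/\tau\}$.
\end{itemize}
For $0<t<\tau$, define the relatively open set
\[
U_t(G)\equiv\{x\in\HH:\ \omega_G(x)-|G(x)|>t,\ H_G(x)<\tau-t\}.
\]
It decreases in $t$. Since $\omega_G$ and $H_G$ are $1$-Lipschitz in $G$,
\begin{equation}\label{E:Lip}
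U_{t+2\eps}(G)\subset U_t(G')\qquad\text{if }\|G-G'\|_{C^2(\R^n)}\le\eps.
\end{equation}
Also, by $(H2)$,
\begin{equation}\label{E:High}
U_t(G)\cap\{x_n\ge1\}\subset\{\omega_G<\tau\}.
\end{equation}

In this section a \textit{cube} is a closed unit lattice cube in $\HH$. The \textit{base cubes} are $Q_y\equiv(y,0)+[0,1]^n$, $y\in\Z^{n-1}$. Two cubes are \textit{linked} in a set if they meet a common component of it. Let $N_t(G)$ be the number of base cubes linked to $Q_0$ in $U_t(G)$, and let
\[
\psi_t(V)\equiv\PP(N_t(F)\ge V).
\]

\subsection{A Topological Lower Bound}

The condition $n\ge m+2$ enters through the next lemma. It is a waist inequality for Urysohn width; see~\cite{BB22} for related statements. In the lemma and its proof, distances in $\R^n$ are taken in the supremum norm.

\begin{lemma}\label{L:Top}
Let $n\ge m+2$ and $D=[-1,1]^n$. Let
\[
G:\Sph^m\times D\to\R^m,\qquad u:\Sph^m\times D\to\R,\qquad\pi:\Sph^m\times D\to D
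\]
be continuous, with $G$ odd and $u,\pi$ even in $\theta\in\Sph^m$. Assume that $\pi_j(\theta,x)=x_j$ whenever $x_j=\pm1$. Then there are a $\theta$ and a compact connected set $\Gamma\subset\{\theta\}\times D$ on which $G=0$, $u$ is constant and $|\pi|\le1/2$, and such that $\pi(\Gamma)$ has diameter at least $1/4$.
\end{lemma}

\begin{proof}
Suppose not. Consider the compact set $\mc Z\equiv\{G=0,\ |\pi|\le1/2\}\subset\R P^m\times D$ and the map $p\equiv([\theta],u):\mc Z\to\R P^m\times\R$. Call a set \textit{small} if its image under $\pi$ has diameter less than $1/4$.

All components of a fiber of $p$ are small. In a compact space, a component is the intersection of its clopen neighborhoods. So each fiber is covered by finitely many disjoint small open subsets of $\mc Z$. By compactness, these sets also cover $p^{-1}(O)$ for some neighborhood $O$ of the image point. The target has dimension $m+1$, so these neighborhoods have a finite open refinement that covers $p(\mc Z)$ with multiplicity at most $m+2$. Pulling it back and splitting each preimage, we cover $\mc Z$ by finitely many small open sets with multiplicity at most $m+2$.

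Let $\phi_k$ be a subordinate partition of unity, choose $z_k$ in the $\pi$-image of the $k$-th set, and put $\tilde\pi\equiv\sum_k\phi_kz_k$. Then $|\tilde\pi-\pi|\le1/4$ on $\mc Z$, and $\tilde\pi(\mc Z)$ lies in finitely many simplices of dimension at most $m+1<n$. Choose $z\notin\tilde\pi(\mc Z)$ with $|z|<1/4$. By Tietze's theorem, extend $\tilde\pi$ to $\R P^m\times D$, keeping $|\tilde\pi-\pi|\le1/4$.

Now $(G,\tilde\pi-z)$ is a section of the sum of $m$ tautological line bundles and a trivial bundle of rank $n$. It has no zero, because a zero would lie in $\mc Z$. On the face $x_j=\pm1$ we have $\pm(\tilde\pi_j-z_j)>0$. So the linear homotopy to the section $((\theta_1,\dots,\theta_m),x)$ has no zero on the boundary. This last section has exactly one zero, which is transversal. That contradicts the homotopy invariance of the number of zeros modulo $2$.
\end{proof}

\begin{theorem}\label{T:Lower}
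For all large $V$, we have $\psi_{\tau/8}(V)\ge V^{-C}$.
\end{theorem}

\begin{proof}
Let $F_0,\dots,F_m$ be independent copies of $F$. For $\theta\in\Sph^m$, the field $F_\theta\equiv\sum_j\theta_jF_j$ has the law of $F$. The associated functions $\omega_\theta$ and $H_\theta$ are even in $\theta$. Let $R$ be large, and let $\Theta$ be an $R^{-2}$-net of $\Sph^m$ with at most $CR^{2m}$ points. By Borell's inequality and Lemma~\ref{L:Bad}, with probability at least $1/2$ both of the following hold:
\begin{itemize}
\item $\|F_j\|_{C^2(C_{3R})}\le R$ for all $j$;
\item for $\theta\in\Theta$, every component of $\{\omega_\theta\le2\tau\}$ that meets $C_{3R}$ has diameter less than $\sqrt R$.
\end{itemize}
We work on this event. Each $F_\theta$ is within $C/R$ in $C^2(C_{3R})$ of some $F_{\theta'}$ with $\theta'\in\Theta$. Hence, for every $\theta\in\Sph^m$, each path in $\{\omega_\theta<\tau\}$ that starts in $C_{2R}$ has diameter less than $\sqrt R$. By $(H2)$, on $\HH\cap C_{2R}$ the function $H_\theta$ is therefore $1$-Lipschitz with respect to $F_\theta\in C^2(C_{3R})$. In particular it is continuous in $(\theta,x)$. It also equals $\tau$ where $x_n=R$.

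Apply Lemma~\ref{L:Top} on $[-R,R]^{n-1}\times[0,R]$, with $G=F_\theta$ and
\[
\pi=\big(x'/R,\ 2H_\theta/\tau-1\big),\qquad u=H_\theta+\min\{\omega_\theta,\tau/5\}.
\]
We get a $\theta$ and a connected set $\Gamma\subset Z(F_\theta)$ on which $u$ is constant and $\tau/4\le H_\theta\le3\tau/4$. On $\Gamma\cap\{\omega_\theta\ge\tau/5\}$ the function $H_\theta$ takes at most one value. On the rest of $\Gamma$ it takes countably many values, by $(H1)$. Since $\Gamma$ is connected, $H_\theta$ is constant on $\Gamma$.

It follows that the horizontal projection of $\Gamma$ has diameter at least $R/4$, and that $\min\{\omega_\theta,\tau/5\}$ is constant on $\Gamma$. The set $\Gamma$ is too large to lie in $\{\omega_\theta<\tau\}$, so $\omega_\theta\ge\tau/5$ on $\Gamma$. Hence $\Gamma\subset U_{\tau/8}(F_{\theta'})$ for some $\theta'\in\Theta$.

Thus $U_{\tau/8}(F_{\theta'})\cap C_{2R}$ contains a path of horizontal diameter at least $R/4$. By \eqref{E:High}, each of its excursions above height $1$ has diameter less than $\sqrt R$. So it meets at least $c\sqrt R$ base cubes. A union bound over $\theta'$ and base cubes gives $1/2\le CR^{2m+n-1}\psi_{\tau/8}(c\sqrt R)$.
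\end{proof}

\subsection{A Sharp Threshold}

Let $(G_i)$ be a countable family of independent centered Gaussian fields, and let $\Omega_i$ be measurable sets with $\PP(G_i\in\Omega_i)\le p\le1/2$. Call $i$ \textit{exceptional} if $G_i\in\Omega_i$. An \textit{exploration} is first told the exceptional indices, the corresponding $G_i$, and some auxiliary independent random variables. It then reads further $G_i$ one at a time, each choice depending measurably on what it knows. Let $\mc F$ be the $\sigma$-algebra of everything it learns, and let $J$ be the set of indices that are exceptional or eventually read. Let $P_s$ be the Ornstein--Uhlenbeck semigroup of $(G_i)$.

The proof of the next lemma adapts that of Schramm and Steif~\cite{SS10}. Hypercontractivity pays for the exceptional indices.

\begin{lemma}\label{L:Noise}
Suppose that $\PP(i\in J)\le\delta$ for all $i$. Then, for every square-integrable function $g$ of $(G_i)$, every $s>0$ and every integer $N\ge1$,
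\[
\|\E(P_sg\mid\mc F)-\E g\|_2\le\Big(N\sqrt{\delta+2p^{\tanh s}}+e^{-sN}\Big)\|g\|_2.
\]
\end{lemma}

\begin{proof}
By martingale convergence and density, we may assume that the exploration makes finitely many steps and that $g$ depends on finitely many $G_i$. Given $\mc F$, the $G_i$ with $i\notin J$ are independent, each conditioned to lie outside $\Omega_i$.

Write the orthogonal (Efron--Stein) decomposition $g=\sum_Sg_S$. Here $g_S$ depends only on the variables in $S$ and has mean zero in each of them. The function $\phi_S\equiv P_sg_S$ has the same properties, and $\|\phi_S\|_2\le e^{-s|S|}\|g_S\|_2$.

In the variable $G_i$, let $\Pi_i$ be the orthogonal projection onto the functions that vanish on $\Omega_i$ and have mean zero. Put $\Pi_S\equiv\prod_{i\in S}\Pi_i$. If $v(G_i)$ has mean zero, then
\[
\|(1-\Pi_i)v\|_2^2=\|v1_{\Omega_i}\|_2^2+\frac{(\E\, v1_{\Omega_i})^2}{\PP(G_i\notin\Omega_i)}\le2\|v1_{\Omega_i}\|_2^2.
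\]
H\"older's inequality and the hypercontractive bound $\|P_sv\|_{1+e^{2s}}\le\|v\|_2$ give $\|1_{\Omega_i}P_sv\|_2^2\le p^{\tanh s}\|v\|_2^2$. Since the $\Pi_i$ commute,
\begin{equation}\label{E:Proj}
\|(1-\Pi_S)\phi_S\|_2^2\le\sum_{i\in S}\|(1-\Pi_i)\phi_S\|_2^2\le2|S|p^{\tanh s}\|g_S\|_2^2.
\end{equation}

Fix $j\ge1$ and let $\phi\equiv\sum_{|S|=j}\phi_S$. Condition on $\mc F$, and decompose $\phi$ again, now with respect to the conditional laws of the variables outside $J$. If $|S|=j$ and $S\cap J=\emptyset$, only $\phi_S$ contributes to the $S$-component. This component equals $\Pi_S\phi_S$, and its conditional norm is at least $\|\Pi_S\phi_S\|_2$. Therefore
\[
\E(\phi^2\mid\mc F)\ge\E(\phi\mid\mc F)^2+\sum_{|S|=j}1_{\{S\cap J=\emptyset\}}\|\Pi_S\phi_S\|_2^2.
\]
Take expectations, and use \eqref{E:Proj} and $\PP(S\cap J\ne\emptyset)\le j\delta$. We get
\[
\|\E(\phi\mid\mc F)\|_2^2\le j\big(\delta+2p^{\tanh s}\big)\sum_{|S|=j}\|g_S\|_2^2.
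\]
Sum the square roots over $1\le j\le N$ by the Cauchy--Schwarz inequality. The terms with $|S|>N$ have total norm at most $e^{-sN}\|g\|_2$.
\end{proof}

The next lemma, proved in Appendix~\ref{A:Dec}, lets us explore $F$ near $\partial\HH$. Its error bound holds on all of $\R^n$.

\begin{lemma}\label{L:Dec}
The field $F$ can be realized as a sum $\sum_iG_i$ of independent centered Gaussian fields, with associated points $y_i\in\R^{n-1}$ and a constant $a\ge1$, so that the following holds. For every large $\rho$ there are sets $\Omega_i$ with $\PP(G_i\in\Omega_i)\le e^{-\rho^4}$ and a random field $\tilde F$ such that:
\begin{itemize}
\item[(1)] $\|\tilde F-F\|_{C^2(\R^n)}\le1/(2\rho)$ a.s.;
\item[(2)] on the closed $1$-neighborhood of the cube with corner $x$, the field $\tilde F$ is determined by the exceptional $G_i$ and a fixed finite set of $G_i$ with $|y_i-x'|\le C(\rho+|x_n|)^a$.
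\end{itemize}
\end{lemma}

\begin{theorem}\label{T:Half}
Let $K\equiv an+11$, and let $\rho$ be sufficiently large. Suppose that $0<t\le\tau/2$, $V_0\ge1$, $\psi_t(V_0)\le\rho^{-K}$ and $V\ge\rho^KV_0$. Then
\[
\psi_{t+3/\rho}(V)\le\tfrac12\psi_t(V).
\]
\end{theorem}

\begin{proof}
Let $\tilde U\equiv U_{t+2/\rho}(\tilde F)$. By Lemma~\ref{L:Dec} and \eqref{E:Lip},
\begin{equation}\label{E:Sandwich}
U_{t+3/\rho}(F)\subset\tilde U\subset U_{t+1/\rho}(F),\qquad\{\omega_{\tilde F}<\tau\}\subset\mc B.
\end{equation}
Mark each base cube independently with probability $1/V$. Call a base cube \textit{active} if it is marked, or linked in $\tilde U$ to a marked cube. A given base cube is active with probability at most $\psi_t(V_0)+(V_0+1)/V\le3\rho^{-K}$.

We define an exploration. To \textit{inspect} a cube is to read the variables in Lemma~\ref{L:Dec}(2), which determines $\tilde F$ and $\omega_{\tilde F}$ on it. To \textit{resolve} a cube $Q$, we inspect it and follow the components of $\HH\cap\{\omega_{\tilde F}<\tau\}$ that meet it, inspecting the cubes they meet. This takes finitely many steps, and by $(H2)$ it determines $\tilde U\cap Q$.

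We resolve all marked cubes and follow the components of $\tilde U$ that meet them, resolving the cubes they meet. If $Q_0$ is found to be active, we do the same starting from $Q_0$. These tasks are interleaved so that every step is eventually made. Then the event
\[
\mc A\equiv\{Q_0\text{ is active and }N_{t+2/\rho}(\tilde F)\ge V\}
\]
belongs to $\mc F$. By \eqref{E:Sandwich} and the independence of the marks,
\begin{equation}\label{E:A}
\PP(\mc A)\ge(1-e^{-1})\psi_{t+3/\rho}(V).
\end{equation}

Next we bound $\PP(i\in J)$. Suppose that $Q_0$ is not active. By \eqref{E:High}, every resolved cube is an active base cube or is linked in $\mc B$ to one. Every inspected cube is resolved or is linked in $\mc B$ to a resolved cube. Let $D_y$ be the largest distance from $Q_y$ to a cube reached from it by at most two links in $\mc B$. Lemma~\ref{L:Bad} and a union bound give $\PP(D_y\ge r)\le Ce^{-r^c}$. If $G_i$ is read, then $|y-y_i|\le C(\rho+D_y)^a$ for some active $Q_y$. For the $y$ within $C(2\rho)^a$ of $y_i$ we use the probability of being active, and for the others we use the tail of $D_y$. Adding the events that $Q_0$ is active or $i$ is exceptional, we obtain
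\[
\PP(i\in J)\le3\rho^{-K}+e^{-\rho^4}+C\rho^{an-K}+C\sum_{|y-y_i|\ge\rho}e^{-|y-y_i|^c}\le\rho^{-10}.
\]

Finally, let
\[
g\equiv\rho\int_t^{t+1/\rho}1_{\{N_r(F)\ge V\}}\,dr.
\]
Then $0\le g\le1$, $g=1$ on $\mc A$, and $\PP(g\ne0)\le\psi_t(V)\le1/2$. By stationarity, the Cameron--Martin norm of $F$ controls the $C^2(\R^n)$-norm. So \eqref{E:Lip} shows that $g$ is $C\rho$-Lipschitz in Cameron--Martin directions. Its Malliavin derivative $Dg$ is therefore bounded by $C\rho$, and it vanishes a.s.\ on $\{g=0\}$. Using $(1-e^{-sk})^2\le sk$ in the $k$-th Wiener chaos, we get
\[
\|g-P_sg\|_2^2\le s\,\E\|Dg\|^2\le Cs\rho^2\psi_t(V).
\]
Combine this with Lemma~\ref{L:Noise}, taking $s=\rho^{-3}$, $N=\lceil\rho^4\rceil$, $p=e^{-\rho^4}$ and $\delta=\rho^{-10}$. The result is
\[
\|\E(g\mid\mc F)-\E g\|_2^2\le C\rho^{-1}\psi_t(V).
\]
On $\mc A$ we have $\E(g\mid\mc F)-\E g\ge1/2$. So $\PP(\mc A)\le C\rho^{-1}\psi_t(V)$, and \eqref{E:A} finishes the proof.
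\end{proof}

\subsection{An Unbounded Path of Zeros}

For $0<\vs\le1/2$, call $x\in Z(G)$ \textit{$\vs$-regular} if $\lambda(G(x))\ge\vs$ and $\|G\|_{C^2(B(x,\vs))}\le1/\vs$. A \textit{$\vs$-regular ray} of $G$ is a path $\gamma:[0,\infty)\to Z(G)$ of $\vs$-regular points with $|\gamma(s)|\to\infty$. A \textit{regular ray} is one that is $\vs$-regular for some $\vs$. The implicit function theorem gives the following two facts, in which $c$, $C$ and $\vs'$ can be taken to be fixed powers of $\vs$.
\begin{itemize}
\item[$(R1)$] If $x$ is $\vs$-regular, $y\in Z(G)$ and $|x-y|\le c$, then $x$ and $y$ are joined by a $1$-Lipschitz path $[0,1]\to Z(G)$ of $\vs'$-regular points.
\item[$(R2)$] If $h$ has $C^2$-norm at most $c$ on the $\vs$-neighborhood of a $\vs$-regular ray $\gamma$ of $G$, then $G+h$ has a $\vs'$-regular ray $\tilde\gamma$ with $|\tilde\gamma(s)-\gamma(s)|\le C|h(\gamma(s))|$.
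\end{itemize}
For $(R2)$, one solves $G+h=0$ in the normal space to $Z(G)$ at $\gamma(s)$.

\begin{theorem}\label{T:Ray}
There is a $\vs>0$ such that, with positive probability, $F$ has a $\vs$-regular ray that eventually stays in $\{|x_n|\le|x'|^{1/100}\}$.
\end{theorem}

\begin{proof}
Let $t_0\equiv\tau/16$. We claim that $\PP(N_{t_0}(F)=\infty)>0$. If not, take a large $\rho_0$, and then $V_0$ with $\psi_{t_0}(V_0)\le\rho_0^{-K}$. Define
\[
k_j\equiv\lceil\sqrt{\rho_j}\rceil,\qquad V_{j+1}\equiv\rho_j^KV_j,\qquad t_{j+1}\equiv t_j+3k_j/\rho_j,\qquad\rho_{j+1}\equiv2^{k_j/K}.
\]
For large $\rho_0$ we have $\rho_{j+1}\ge\rho_j^2$. Hence $t_j<\tau/8$ and $V_{j+1}\le V_0\rho_j^{2K}$ for all $j$. If $\psi_{t_j}(V_j)\le\rho_j^{-K}$, the same bound holds for all larger $t$. So $k_j$ applications of Theorem~\ref{T:Half} give
\[
\psi_{t_{j+1}}(V_{j+1})\le2^{-k_j}=\rho_{j+1}^{-K}.
\]
By induction, $\psi_{\tau/8}(V_0\rho_j^{2K})\le2^{-\sqrt{\rho_j}}$ for all $j$. This contradicts Theorem~\ref{T:Lower} and proves the claim.

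We now move $U_{t_0}(F)$ into $Z(F)$. For $x\in U_{t_0}(F)$, solve $\dot y=-\nabla F(y)^\dagger F(x)$ with $y(0)=x$, where $\dagger$ denotes the right inverse of least norm. Then $F(y(s))=(1-s)F(x)$. Since $|F(x)|<\omega_F(x)$, we have $\lambda(F(y))\ge\omega_F(x)$ as long as $y\in B(x,1)$ and $s\le1$. So the speed is at most $|F(x)|/\omega_F(x)\le1-t_0/A$. Hence $x\mapsto y(1)$ is a continuous map from $U_{t_0}(F)$ to the $(t_0/A)$-regular zeros, and it moves points by less than $1$.

Take a maximal $(c/4)$-separated subset of its image, with $c$ as in $(R1)$, and join two of its points when they are within distance $c$. This graph is locally finite. On $\{N_{t_0}(F)=\infty\}$ it has an infinite component, and so an infinite simple path. By $(R1)$ we get a $\vs$-regular ray within distance $2$ of $U_{t_0}(F)$, with $\vs$ deterministic. By Lemma~\ref{L:Bad} and the Borel--Cantelli lemma, a.s.\ the component of $\mc B$ through $x$ has diameter at most $|x|^{1/200}$ for all large $|x|$. Together with $(H2)$, this gives the bound on $|x_n|$.
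\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Perc}]
The restriction of $F$ to $\R^{m+2}$ is again isotropic, so we may assume $n=m+2$. The covariance tends to $0$ at infinity, so $F$ is ergodic (see \cite[Appendix~B]{Lin}). By Theorem~\ref{T:Ray}, $F$ has a $\vs$-regular ray a.s. Apply $(R2)$ with the constant map $h=-z$.
\end{proof}

\section{Proof of Theorem~\ref{T:Gap}}\label{S:Gap}

Let $1\le l\le d-1$. An \textit{$l$-handle} of $G$ is a pair of embedded spheres of dimensions $l$ and $d-l$ in the regular part of $Z(G)$ that meet transversally at exactly one point. Let $\mc W$ be the space of functions
\[
x\mapsto\re\int_{\Sph^{n-1}}e^{i\xi\cdot x}\phi(\xi)\,d\xi,\qquad\phi\in C^\infty(\Sph^{n-1},\mathbb C),
\]
where $d\xi$ is the normalized surface measure. This space is invariant under rigid motions and differentiation, and its elements tend to $0$ at infinity. The following statement is deterministic.

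\begin{theorem}\label{T:Handle}
Let $G\in C^2(\R^n,\R^m)$ have a regular ray that eventually stays in $\{|x_n|\le|x'|^{1/100}\}$. Then, for some $h\in\mc W^m$, the map $G+h$ has an $l$-handle and a regular ray starting on this handle.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:Gap}]
After a dilation, we may assume that the support of $\mathfrak m$ contains $\Sph^{n-1}$. For $h\in\mc W$, the average of $h(|\xi|\,\cdot)$ with respect to $\mathfrak m$ over $\{||\xi|-1|<\eps\}$ belongs to the Cameron--Martin space of $f_1$. It converges to $h$ in $C^2(\R^n)$ as $\eps\to0$, because $h$ and its derivatives vanish at infinity. So, if $\mc D$ is a countable dense subset of the Cameron--Martin space of $F$, its $C^2(\R^n)$-closure contains $\mc W^m$.

By $(R1)$, $(R2)$ and the stability of compact regular parts of zero sets, the conclusion of Theorem~\ref{T:Handle} survives perturbations that are small in $C^2(\R^n)$. Hence, by Theorem~\ref{T:Ray}, there is a fixed $h\in\mc D$ such that, with positive probability, $F+h$ has an $l$-handle on an unbounded component of its zero set. By the Cameron--Martin theorem, the same is true of $F$. Choose an integer $r$ such that $C_r$ contains such a handle with probability $p>0$.

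Let $R$ be a multiple of $r$, and divide $\overline{C_R}$ into $(R/r)^n$ translates of $\overline{C_r}$. Choose one such handle in each open translate that has one. These handles are disjoint, and they lie on components of $Z(F)\cap\overline{C_R}$ that meet $\partial C_R$. The zero set is orientable. Taking intersection numbers with the $(d-l)$-spheres shows that the $l$-spheres are linearly independent in homology. Therefore
\[
\E\, b_l(Z(F)\cap\overline{C_R})\ge\E\beta_l(R;F)+p(R/r)^n,
\]
and so $\mu_{l;F}\ge\nu_{l;F}+p/|C_r|$.
\end{proof}

To prove Theorem~\ref{T:Handle}, we first arrange that the ray starts on a large cylinder, in general position, and never enters it.

\begin{lemma}\label{L:Exit}
For $G$ as in Theorem~\ref{T:Handle}, there is a $\vs_1>0$ with the following property. For arbitrarily large $\rho$, there are $h\in\mc W^m$ and a $\vs_1$-regular ray of $G+h$ such that:
\begin{itemize}
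\item[(1)] the ray starts at a point $y$ with $|y'|=\rho$, and lies in $\{|x'|\ge\rho,\ |x_n|\le2|x'|^{1/100}\}$;
\item[(2)] the restriction of $\nabla(G+h)(y)$ to $\{(y',0),e_n\}^\perp$ has $m$ singular values at least $\vs_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho_0$ be large; no constant below depends on it. Let $x_0$ be the last point of the ray on $\{|x'|=\rho_0\}$, and discard the part of the ray before it. Fix a small $\eps>0$, and let $x_1$ be obtained by moving $x_0$ a distance $\eps$ towards the axis. Put
\[
J(x)\equiv\int_{\Sph^{n-1}}e^{i\xi\cdot x}\,d\xi,\qquad h_0\equiv-G(x_1)J(\cdot-x_1).
\]
Then $\|h_0\|_{C^2}\le C\eps$ and $x_1\in Z(G+h_0)$. By $(R2)$ and $(R1)$, $G+h_0$ has a uniformly regular ray $\gamma$ starting at $x_1$. Since $J$ decays, far from $x_0$ the ray has moved by less than $\eps/2$. So $\gamma\cap\{|x'|\le\rho_0-\eps/2\}\subset B(x_0,R_0)$ for a constant $R_0$.

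For $0\le k\le N$, let $z_k$ be the last point of $\gamma$ on $\{|x'|=\rho_0-\eps+k\eps/(2N)\}$. All these points lie in $B(x_0,R_0)$. If $N$ is a large constant, $(R1)$ therefore joins some $z_j$ to some $z_k$, $j<k$, by a $1$-Lipschitz path $\alpha:[0,1]\to Z(G+h_0)$. Put $\eps_1\equiv\eps/(4N)$, let $s_0$ minimize $|\alpha(s)'|-\eps_1s$, and set $y\equiv\alpha(s_0)$ and $\rho\equiv|y'|$. Then $\rho\le|z_j'|+\eps_1\le|z_k'|-\eps_1$. Follow $\alpha$ from $y$ to $z_k$, and then follow $\gamma$. Every point $x$ of this new ray satisfies
\begin{equation}\label{E:Spike}
|x'|\ge\rho+\eps_1\min\{1,|x-y|\}.
\end{equation}

The functions $\partial_kJ(\cdot-y)$ vanish at $y$, and their gradients there are $-e_k/n$. The subspace in (2) has dimension $n-2\ge m$. So, using the singular value decomposition, for any $\eps_2>0$ we find $h_1\in\mc W^m$ with $h_1(y)=0$ and $\|h_1\|_{C^2}\le C\eps_2$ that increases all $m$ singular values by $\eps_2$. By $(R2)$, adding $h_1$ moves each point $x$ of the ray by at most $C\eps_2\min\{1,|x-y|\}$. For a small constant $\eps_2$, \eqref{E:Spike} shows that the ray stays in $\{|x'|\ge\rho\}$. It also stays within a bounded distance of the original ray. Take $h=h_0+h_1$.
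\end{proof}

Rotate so that $y=(\rho,0,\dots,0,y_n)$, and write $x''\equiv(x_2,\dots,x_{n-1})$. Put
\begin{gather*}
\kappa\equiv\rho^{1/10},\qquad\Lambda\equiv\log^2\rho,\qquad x_*\equiv y-\kappa^{-1}\Lambda e_1,\\
\zeta(x)\equiv\kappa\big(-(x-x_*)_1+i(x-x_*)_n\big).
\end{gather*}
The next lemma, proved in Appendix~\ref{A:Beam}, provides waves that are of order one at $x_*$ and negligible along the ray.

\begin{lemma}\label{L:Beam}
For large $\rho$, $j\in\{1,3\}$ and $k\in\{0,1,2\}$, there is a smooth function $E_{jk}:\R^n\to\mathbb C$ with the following properties. Let $Y$ be a real harmonic homogeneous polynomial of degree $k$ in $x''$, with coefficients at most $\rho$ in absolute value.
\begin{itemize}
\item[(1)] The real and imaginary parts of $YE_{jk}$ belong to $\mc W$.
\item[(2)] On $\{|x'|\ge\rho-1/\kappa,\ |x_n|\le|x'|^{1/50}\}$, the $C^2$-norm of $YE_{jk}$ is at most $\rho^Ce^{-\Lambda}$.
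\item[(3)] $\|e^{-j\zeta}E_{jk}-1\|_{C^1(B(x_*,1))}\le C/\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:Handle}]
Replace $G$ by the map $G+h$ of Lemma~\ref{L:Exit}, with $\rho$ large. Choose orthonormal coordinates $x''=(p,s)\in\R^m\times\R^{d-2}$ with $\partial_sG(y)=0$. After multiplying $G$ by a matrix that is bounded together with its inverse, we may assume $\partial_pG(y)=\mathrm{Id}$. Use the rescaled coordinates $\zeta$, $P\equiv\kappa^{9/10}p$ and $S\equiv\kappa^{4/5}s$ on the region
\[
D\equiv\{|P|,|S|,|\im\zeta|\le K_0,\ -\Lambda-1\le\re\zeta\le K_0\},
\]
where $K_0$ is a large constant. This region lies in $B(y,C\kappa^{-4/5})$. Taylor's formula at $y$ gives $\kappa^{9/10}G=P+O(\kappa^{-1/10}\Lambda)$ in $C^1(D)$, in the rescaled coordinates.

Write $S=(S^+,S^-)\in\R^{l-1}\times\R^{d-l-1}$ and $Q(S)\equiv|S^+|^2-|S^-|^2$. The polynomial $Y\equiv Q(S)-\kappa^{-1/5}(2l-d)P_m^2$ is harmonic in $x''$. Define
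\[
h\equiv\kappa^{-9/10}\big(-P_m\re E_{11}+Y\re E_{12}+\im E_{30}\big)e_m\in\mc W^m.
\]
Put $w\equiv e^\zeta$. By Lemma~\ref{L:Beam}(3), as $\rho\to\infty$ the map $\kappa^{9/10}(G+h)$ is $o(1)$-close in $C^1(D)$ to the model $(P_1,\dots,P_{m-1},g)$, where
\[
g\equiv P_m(1-\re w)+Q(S)\re w+\im w^3.
\]

The model has an $l$-handle. Indeed, where $|\im\zeta|<\pi/2$, write $w=1-a+it$ with $a<1$, and put $a^*\equiv P_m-Q(S)+3(a-2)t$. Then $g=aa^*+Q(S)+3t-t^3$. Substitute $a=(u_0+v_0)/2$ and $a^*=2(u_0-v_0)$, and put $u\equiv(u_0,S^+)\in\R^l$ and $v\equiv(v_0,S^-)\in\R^{d-l}$. We get
\[
g=|u|^2-|v|^2+3t-t^3,
\]
for which $0$ is a regular value. In $\{P_1=\dots=P_{m-1}=0\}$, consider
\[
\{v=0,\ |u|^2=t^3-3t,\ -\sqrt3\le t\le0\}\quad\text{and}\quad\{u=0,\ |v|^2=3t-t^3,\ 0\le t\le\sqrt3\}.
\]
These are spheres of dimensions $l$ and $d-l$. On them $|a|\le\sqrt2/2$, so they lie inside $D$ if $K_0$ is large. They meet only at $u=v=t=0$, which is the point $x_*$. Their tangent spaces there are the $u$-space and the $v$-space, so they form an $l$-handle.

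The model also vanishes on the segment $\{P=S=0,\ \zeta\in[-\Lambda,0]\}$, which joins $x_*$ to $y$. Along it, $dg=(1-w)\,dP_m+3w^3\,d\im\zeta$ with $0<w\le1$. So the model is uniformly non-degenerate there, and its $C^2$-norm on $D$ is bounded independently of $\rho$. By the implicit function theorem, for large $\rho$ the map $G+h$ has an $l$-handle, joined by a compact path of regular zeros to every zero that is $o(1)$-close to $y$ in the rescaled coordinates.

By Lemma~\ref{L:Beam}(2), the $C^2$-norm of $h$ on the $(1/\kappa)$-neighborhood of the ray is smaller than any power of $1/\rho$. So $(R2)$, with $\vs=1/\kappa$, gives a regular ray of $G+h$ starting at such a zero. Joining the path to this ray finishes the proof.
\end{proof}

\appendix

\section{Clusters of Irregular Points}\label{A:Bad}

\begin{proof}[Proof of Lemma~\ref{L:Bad}]
Let $k$ be the covariance function of $f_1$. The Fourier transform of the surface measure on $\Sph^{n-1}$ and its derivatives are $O(|x|^{-a_0})$. So \eqref{E:Spectral} gives $|\partial^\alpha k(x)|\le C|x|^{-a_0}$ for $|\alpha|\le4$.

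We select well separated points along a dyadic tree, as in~\cite{Ra15}. Fix a large constant $T$. Let $\Gamma\subset\mc B$ be connected, with diameter greater than $2T^j$, $j\ge1$. For $x\in\Gamma$ and $i\le j$, define $\Pi_0(x)\equiv\{x\}$ and $\Pi_i(x)\equiv\Pi_{i-1}(x)\cup\Pi_{i-1}(\hat x)$, where $\hat x\in\Gamma$ is chosen with $|\hat x-x|=T^i$. Round all points to $\Z^n$. Given the rounded root, the number $n_i$ of possible rounded sets satisfies $n_i\le CT^{ni}n_{i-1}^2$. So $n_j\le C_1^N$, where $N\equiv2^j$ and $C_1$ depends only on $n$ and $T$.

Fix one such set, and let $B_1,\dots,B_N$ be the balls of radius $n+2$ around its points. As seen from any one ball, the others form groups of $2^{i-1}$ balls at distance at least $T^i/2$, for $1\le i\le j$. So the covariances between a derivative of order at most $2$ in one ball and such derivatives in the other balls, one from each, have absolute sum at most $C\sum_i2^iT^{-a_0i}$. We fix $T$ so that this is small. The constants below do not depend on $A$, $\tau$ or $j$.

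If the set arises from $\mc B$, then each ball $B_p$ has one of two properties:
\begin{itemize}
\item[(a)] $\|F\|_{C^2(B_p)}\ge A-1$;
\item[(b)] $\max\{|F|,\lambda(F)\}\le CA\tau$ at some point of $B_p\cap\tau\Z^n$.
\end{itemize}
The sum $\sum_p\|F\|_{C^2(B_p)}$ has mean at most $CN$, and it is a supremum of Gaussian variables of variance at most $CN$. By Borell's inequality, for large $A$, half of the balls satisfy (a) with probability at most $e^{-cA^2N}$.

Now choose $N/2$ balls and one point in each. The covariance matrix of $(F,\nabla F)$ at these points lies between $c\,\mathrm{Id}$ and $C\,\mathrm{Id}$. So the joint density is at most $C^N$ times a product of fixed Gaussian densities. By the computation in \eqref{E:Small} and a union bound, half of the balls satisfy (b) with probability at most $(C\tau^{-n}(A\tau)^{n+1})^{N/2}$.

Altogether, such a $\Gamma$ meets the given cube with probability at most
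\[
CC_1^N\big(e^{-cA^2N}+(CA^{n+1}\tau)^{N/2}\big).
\]
Choose $A$ large and then $\tau$ small. The bound is then at most $Ce^{-2^j}$, which proves the lemma.
\end{proof}

\section{Decomposition near a Hyperplane}\label{A:Dec}

\begin{proof}[Proof of Lemma~\ref{L:Dec}]
It is enough to decompose one component $f$ of $F$, and then to group $m$ independent copies of each piece. Put $r\equiv|\xi|$ and $w\equiv|\xi_n|=(r^2-|\xi'|^2)^{1/2}$, and let $\mathfrak m_0$ be the image of $\mathfrak m$ under $\xi\mapsto r$. On the sphere of radius $r$, the variable $\xi'$ has density $c_nr^{2-n}/w$.

Choose a smooth real $\chi$, supported in $[-1,1]$, with $\sum_{k\in\Z}\chi(\cdot-k)^2=1$. Put $\chi_k\equiv\chi(\log_2(r+1/w)-k)$. Since $r+1/w\ge2$, only $k\ge1$ occur. Define $q_k(x)\in L^2(\mathfrak m_0;\R^2)$ by
\[
q_k(x)(r)\equiv c\int_{|\xi'|<r}e^{i\xi'\cdot x'}\chi_k\Big(\frac{r^{2-n}}w\Big)^{1/2}(\cos wx_n,\sin wx_n)\,d\xi'.
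\]
Let $W_k$ be independent white noises on $L^2(\R^{n-1};L^2(\mathfrak m_0;\R^2))$, and let
\[
f^{(k)}(x)\equiv\int_{\R^{n-1}}\langle q_k(x'-y,x_n),dW_k(y)\rangle.
\]
By Plancherel's theorem, for the right constant $c$, the field $f^{(k)}$ is stationary with spectral measure $\chi_k^2\mathfrak m$. So we may take $f=\sum_kf^{(k)}$.

By \eqref{E:Spectral}, $\int w^{-a_0}d\mathfrak m<\infty$, and therefore $\mathfrak m(\chi_k\ne0)\le C2^{-ck}$. H\"older's inequality gives $\int(1+r)^5\chi_k^2\,d\mathfrak m\le C2^{-ck}$. Hence, by Kolmogorov's theorem,
\begin{equation}\label{E:Piece}
\E\|f^{(k)}\|_{C^2(B(x,n))}\le C2^{-ck}.
\end{equation}
On the support of $\chi_k$ we have $2^{-k-1}\le w\le r\le2^{k+1}$. Integrating by parts $3n$ times in $\xi'$, we find an integer $B=B(n)\ge1$ with
\begin{equation}\label{E:Kernel}
\|\partial^\alpha q_k(x)\|\le C\big(2^k(1+|x_n|)\big)^B(1+|x'|)^{-3n},\qquad|\alpha|\le3.
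\end{equation}

For each $k$, partition $\R^{n-1}$ into cubes $S$ of side $L_k\equiv4^{Bk}$. For $i=(k,S)$, let $G_i$ be the part of the integral defining $f^{(k)}$ that is taken over $S$, and let $y_i$ be the center of $S$. These fields are independent. For $x\in\Z^n$, put
\[
d_i(x)\equiv\mathrm{dist}(x',S),\quad m_i(x)\equiv\E\|G_i\|_{C^2(B(x,n))},\quad\ell_i(x)\equiv\log(L_k+d_i(x)+|x_n|).
\]
Jensen's inequality with \eqref{E:Piece}, and Kolmogorov's theorem with \eqref{E:Kernel}, give
\begin{equation}\label{E:Block}
m_i(x)\le C\min\Big\{2^{-ck},\ \big(2^k(1+|x_n|)\big)^B(1+d_i(x))^{-2n}\Big\}.
\end{equation}
Call $i$ exceptional if $\|G_i\|_{C^2(B(x,n))}>\rho^3\ell_i(x)m_i(x)$ for some $x\in\Z^n$. We have $\ell_i\ge1$, and at most $Ce^{nu}$ points $x$ have $\ell_i(x)\le u$. So Borell's inequality bounds the probability of being exceptional by $\sum_x2e^{-c\rho^6\ell_i(x)^2}\le e^{-\rho^4}$ for large $\rho$.

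Let $a\ge2B$, $D\equiv(\rho+|x_n|)^a$ and $I(x)\equiv\{i:L_k\le D,\ d_i(x)\le D\}$. An index $i\notin I(x)$ is of one of two kinds.
\begin{itemize}
\item It may satisfy $d_i(x)\ge\max\{L_k,D\}$. Then $m_i(x)\le Cd_i(x)^{1-2n}$ by \eqref{E:Block}, and these indices contribute at most $C/D$ to $\sum\ell_i(x)m_i(x)$.
\item Otherwise $L_k>D$ and $d_i(x)<L_k$. There are at most $C$ such indices for each $k$, and each contributes at most $Ck2^{-ck}$.
\end{itemize}
Hence $\sum_{i\notin I(x)}\ell_i(x)m_i(x)\le CD^{-c_1}$, with $c_1>0$ independent of $a$. In particular $\sum_iG_i$ converges absolutely in $C^2_{\rm loc}$ a.s. Fix $a\ge5/c_1$.

Let $\tilde f_x$ be the sum of the $G_i$ for which $i\in I(x)$ or $i$ is exceptional. Then
\[
\|\tilde f_x-f\|_{C^2(B(x,n))}\le C\rho^3D^{-c_1}\le C\rho^{-2}.
\]
Gluing the $\tilde f_x$ by a smooth periodic partition of unity subordinate to the balls $B(x,n)$ gives the required field.
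\end{proof}

\section{Gaussian Beams}\label{A:Beam}

\begin{proof}[Proof of Lemma~\ref{L:Beam}]
We use spherical waves with a complex center, a device that goes back to~\cite{De71}. Define the entire function $\Phi$ by $\Phi(v\cdot v)=\int_{\Sph^{n-1}}e^{\xi\cdot v}d\xi$ for $v\in\mathbb C^n$. Then $\Phi^{(k)}(\sigma^2)=c_k\sigma^{1-k-n/2}I_{k-1+n/2}(\sigma)$, where $I$ is the modified Bessel function. Its standard asymptotics give
\begin{align}
|\Phi^{(k)}(\sigma^2)|&\le C(1+|\sigma|)^{-k}e^{\re\sigma}&&\text{for }\re\sigma\ge0,\label{E:Bessel1}\\
\Phi^{(k)}(\sigma^2)&=c\,2^{-k}\sigma^{-k-(n-1)/2}e^\sigma\big(1+O(|\sigma|^{-1})\big)&&\text{for }|\arg\sigma|\le\pi/4.\label{E:Bessel2}
\end{align}
Put $\sigma_0\equiv\rho/(j\kappa)$, $r\equiv(\rho^2+\sigma_0^2)^{1/2}$ and $q(x)\equiv(r+ix_n)^2-|x'|^2$. Let $\sigma\equiv\sqrt q$ with $\re\sigma\ge0$, and define
\[
E_{jk}(x)\equiv\Phi^{(k)}(q(x))/\Phi^{(k)}(q(x_*)).
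\]

We have $\Phi(q(x))=\int_{\Sph^{n-1}}e^{i\xi\cdot x}e^{r\xi_n}d\xi$. Since $Y$ is harmonic of degree $k\le2$, direct differentiation gives $Y(\partial)\Phi(q)=(-2)^kY\Phi^{(k)}(q)$. This proves (1).

On $B(x_*,1)$ we have $q=\sigma_0^2+O(\rho^{51/50})$, while $\sigma_0^2$ is of order $\rho^{9/5}$. Also $r=\rho(1+O(\kappa^{-2}))$. Therefore $\sigma=\sigma_0(1+O(\kappa^{-2}))$, and
\begin{equation}\label{E:Phase}
\nabla\sigma=(-x',\,ir-x_n)/\sigma=j\nabla\zeta+O(1/\kappa).
\end{equation}
By \eqref{E:Bessel2}, $\nabla E_{jk}/E_{jk}=(1+O(1/\sigma_0))\nabla\sigma=j\nabla\zeta+O(1/\kappa)$. Since $e^{-j\zeta}E_{jk}=1$ at $x_*$, this proves (3).

For (2), we use the identities
\[
\re\sigma\cdot\im\sigma=rx_n,\qquad(\re\sigma)^2-(\im\sigma)^2=r^2-|x|^2.
\]
At $y$ they give $(\re\sigma)^2\ge\sigma_0^2-y_n^2$. With \eqref{E:Phase}, we get $\re\sigma(x_*)\ge\sigma_0+\Lambda-1$, and so
\begin{equation}\label{E:Denominator}
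|\Phi^{(k)}(q(x_*))|\ge\rho^{-C}e^{\sigma_0+\Lambda}.
\end{equation}
Now let $x$ lie in the region of (2). If $\re\sigma\ge\sigma_0$, then $|\im\sigma|\le C\kappa|x_n|$. Hence
\[
(\re\sigma)^2\le\sigma_0^2+\rho^2-|x'|^2+C\kappa^2|x'|^{1/25}\le\sigma_0^2+C\sigma_0,
\]
because the middle expression decreases in $|x'|$ for $|x'|\ge\rho-1/\kappa$. So $\re\sigma\le\sigma_0+C$ throughout this region. Each derivative of $Y\Phi^{(k)}(q)$ of order at most $2$ is a sum of terms $\Phi^{(i)}(q)$ times a polynomial in $x$ of degree at most $i$, with coefficients at most $\rho^C$. Since $|x|\le|\sigma|+r$, \eqref{E:Bessel1} bounds each term by $\rho^Ce^{\sigma_0}$. Together with \eqref{E:Denominator}, this proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG91} M.~Aizenman and G.~Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, \textit{J. Stat. Phys.} 63 (1991).

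\bibitem{Al96} K.~S.~Alexander, Boundedness of level lines for two-dimensional random fields, \textit{Ann. Probab.} 24 (1996).

\bibitem{BB22} A.~Balitskiy and A.~Berdnikov, Waist of maps measured via Urysohn width, \textit{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{Bog98} V.~I.~Bogachev, \textit{Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{CL58} S.-S.~Chern and R.~K.~Lashof, On the total curvature of immersed manifolds II, \textit{Michigan Math. J.} 5 (1958).

\bibitem{De71} G.~A.~Deschamps, Gaussian beam as a bundle of complex rays, \textit{Electron. Lett.} 7 (1971).

\bibitem{DRT19} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, \textit{Ann. of Math.} 189 (2019).

\bibitem{DRRV} H.~Duminil-Copin, A.~Rivera, P.-F.~Rodriguez and H.~Vanneuville, Existence of an unbounded nodal hypersurface for smooth Gaussian fields in dimension $d\ge3$, \textit{Ann. Probab.} 51 (2023); arXiv:2108.08008.

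\bibitem{GW15} D.~Gayet and J.-Y.~Welschinger, Expected topology of random real algebraic submanifolds, \textit{J. Inst. Math. Jussieu} 14 (2015).

\bibitem{GW16} D.~Gayet and J.-Y.~Welschinger, Betti numbers of random real hypersurfaces and determinants of random symmetric matrices, \textit{J. Eur. Math. Soc.} 18 (2016).

\bibitem{GM88} M.~Goresky and R.~MacPherson, \textit{Stratified Morse Theory}, Springer, 1988.

\bibitem{Hut20} T.~Hutchcroft, New critical exponent inequalities for percolation and the random cluster model, \textit{Probab. Math. Phys.} 1 (2020).

\bibitem{LS24} A.~Lerario and M.~Stecconi, Maximal and typical topology of real polynomial singularities, \textit{Ann. Inst. Fourier} 74 (2024).

\bibitem{Lin} Z.~Lin, On the topology of Gaussian random zero sets, arXiv:2205.01065.

\bibitem{McA26} M.~McAuley, Limit theorems for non-local functionals of smooth Gaussian fields via quasi-association, arXiv:2601.04002.

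\bibitem{Men86} M.~V.~Menshikov, Coincidence of critical points in percolation problems, \textit{Soviet Math. Dokl.} 33 (1986).

\bibitem{Mui22} S.~Muirhead, Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition, arXiv:2206.10724.

\bibitem{MRV23} S.~Muirhead, A.~Rivera and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler, The phase transition for planar Gaussian percolation models without FKG, \textit{Ann. Probab.} 51 (2023).

\bibitem{NS16} F.~Nazarov and M.~Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, \textit{J. Math. Phys. Anal. Geom.} 12 (2016).

\bibitem{Ra15} B.~R\'ath, A short proof of the phase transition for the vacant set of random interlacements, \textit{Electron. Commun. Probab.} 20 (2015).

\bibitem{Riv21} A.~Rivera, High-dimensional monochromatic random waves approximate the Bargmann--Fock field, preprint, 2021.

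\bibitem{SW19} P.~Sarnak and I.~Wigman, Topologies of nodal sets of random band-limited functions, \textit{Comm. Pure Appl. Math.} 72 (2019).

\bibitem{SS10} O.~Schramm and J.~E.~Steif, Quantitative noise sensitivity and exceptional times for percolation, \textit{Ann. of Math.} 171 (2010).

\bibitem{Sev21} F.~Severo, Sharp phase transition for Gaussian percolation in all dimensions, arXiv:2105.05219.

\bibitem{W21} I.~Wigman, On the expected Betti numbers of the nodal set of random fields, \textit{Anal. PDE} 14 (2021); arXiv:1903.00538.

\bibitem{YSA17} D.~Yogeshwaran, E.~Subag and R.~J.~Adler, Random geometric complexes in the thermodynamic regime, \textit{Probab. Theory Related Fields} 167 (2017).

\end{thebibliography}

\end{document}
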